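\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\dv}{div}

\title{\large\bf EQUILIBRIUM FLUCTUATIONS OF\\ INTERLACING BROWNIAN MOTIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the height function of the dynamical bead model, an infinite reversible system of Brownian motions kept interlaced by hard reflection, converges under diffusive scaling to the additive stochastic heat equation in two space dimensions. This holds at every tilt, with explicit coefficients, and answers a question left open by Cannizzaro, Giles and Toninelli. We use the interlacing kernel to intertwine a flow on one level with a flow on two levels. Stacking these flows gives vector fields tangent to the reflecting boundary, which allow us to replace the collision terms by a linear drift.
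\end{abstract}

{\small\tableofcontents}

\section{Introduction}

In this paper we study the large scale behaviour of an infinite system of interlacing Brownian motions. The particles, or \textit{beads}, live on parallel copies of $\R$, called \textit{threads} and indexed by $n\in\Z$. The bead with label $z=(k,n)$ has position $x_z$, and consecutive threads interlace,
\begin{align*}
x_{(k,n+1)}\le x_{(k,n)}\le x_{(k+1,n+1)},
\end{align*}
as in the following diagram:
\begin{center}
\begin{tabular}{lccccccccc}
thread $n+1$ & $\cdots$ & $\bullet$ & & $\bullet$ & & $\bullet$ & & $\bullet$ & $\cdots$\\
thread $n$ & $\cdots$ & & $\bullet$ & & $\bullet$ & & $\bullet$ & & $\cdots$\\
thread $n-1$ & $\cdots$ & $\bullet$ & & $\bullet$ & & $\bullet$ & & $\bullet$ & $\cdots$
\end{tabular}
\end{center}
We write $(k,n+1)\lhd(k,n)\lhd(k+1,n+1)$, so that the constraints read $x_z\le x_{z'}$ for $z\lhd z'$. Each bead performs a Brownian motion, and two beads that meet push each other apart with equal force:
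\begin{align}\label{sde}
dX_z=dB_z+\sum_{z'\lhd z}dL_{z'z}-\sum_{z'\rhd z}dL_{zz'} .
\end{align}
Here the $B_z$ are independent standard Brownian motions, and $L_{zz'}$ is continuous, non-decreasing and increases only when $X_z=X_{z'}$. The equilibrium measures are Boutillier's bead processes $\bP_\gamma$, indexed by a tilt $\gamma=\cos\theta\in(-1,1)$, see \cite{Boutillier}. We normalise them to have $1/\pi$ beads per unit length. A configuration is a stepped surface, with height function
\begin{align*}
h(r,n)=-\max\{k:x_{(k,n)}\le r\}.
\end{align*}

This is the \textit{dynamical bead model} of Cannizzaro, Giles and Toninelli \cite{CGT}. They show that the infinite system is well posed when started from $\bP_\gamma$. Following Spohn's picture of reversible interface motion \cite{Spohn}, they predict that the diffusively rescaled height converges to a stochastic heat equation with additive noise. They identify what its coefficients should be, and leave the convergence open. Our main result, Theorem \ref{Main} in the text, proves it. In our normalisation the centred field $h_{t/\e^2}(u/\e,v/\e)$ converges as $\e\to0$ to the stationary solution of
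\begin{align}\label{she}
\partial_t\mathsf h=\tfrac12\A\mathsf h+\pi^{-1/2}\dot W,\qquad
\A=(\partial_u+\cot\theta\,\partial_v)^2+\partial_v^2,
\end{align}
where $\dot W$ is space-time white noise.

The difficulty is that the drift of a smooth linear statistic contains the collision terms $dL$, and these have to be replaced by another linear statistic. Such a replacement is known as a Boltzmann-Gibbs principle, after Brox and Rost \cite{BroxRost}. The collision terms appear because the gradient of the statistic takes different values on two beads in contact. We therefore look for a nearby vector field which is \textit{tangent} to the reflecting boundary, and whose divergence is nearly a linear statistic.

The construction resembles one in the work of Assiotis, O'Connell and Warren \cite{AOW}, which extends that of Warren \cite{Warren}. There, the kernel $\Lambda$ that integrates out an interlacing level intertwines a diffusion on one level with a diffusion on two levels that preserves interlacing, and the two-level pieces are stacked to fill a Gelfand-Tsetlin pattern. We do the same with deterministic flows in place of diffusions. If $y$ interlaces with $x$, then every vector field $s$ on the level $x$ satisfies a relation of the form
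\begin{align}\label{introinter}
(s\cdot\nabla_x)\Lambda=\Lambda\,(s\cdot\nabla_x+cs\cdot\nabla_y),
\end{align}
where $c=c(x,y)$ is an explicit stochastic matrix. The two-level flow on the right preserves interlacing, so it does not see the collision terms. We stack these flows in the corners process of the $GUE$ and add a small source on each level. The resulting field has an exactly computable divergence, and a martingale argument shows that it is uniformly close to the prescribed gradient. Uniform closeness is enough because the dynamics contract the supremum norm.

We now mention some related work. The system (\ref{sde}) is a gradient interface model in the variables $x_z$, whose potential is $0$ on $[0,\infty)$ and $+\infty$ elsewhere. For smooth uniformly convex potentials, the hydrodynamic limit is due to Funaki and Spohn \cite{FunakiSpohn}, the static Gaussian limit to Naddaf and Spencer \cite{NaddafSpencer}, and the equilibrium fluctuations to Giacomin, Olla and Spohn \cite{GOS}. The last two papers homogenise the Helffer-Sj\"ostrand operator, which is built from the second derivative of the potential. That derivative is not available here, and our vector fields take the place of the correctors. Laslier and Toninelli \cite{LaslierToninelli} proved a hydrodynamic limit for a reversible lozenge tiling dynamics. Stochastic heat equation limits for Gaussian degenerations of $q$-Whittaker growth were obtained in \cite{BCT,BCF}.

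Several of our tools are borrowed. The description of one thread in terms of its neighbour and independent random weights is classical in random matrix theory \cite{ForresterRains}, and was used for the bead process by Najnudel and Vir\'ag \cite{NajnudelVirag}. Our integration by parts on a single level is close in spirit to the dynamical loop equations of Gorin and Huang \cite{GorinHuang}. The time reversal argument is that of Lyons and Zheng \cite{LyonsZheng}.

The remaining sections are arranged as follows:
\begin{enumerate}[(i)]
\item In Section 2 we set up the model, state two key propositions and deduce the main theorem from them.
\item In Section 3 we construct the tangent vector fields and prove the first proposition, an approximate integration by parts formula.
\item In Section 4 we localise these fields using reflecting $SDEs$ in a finite box and prove the second proposition, the replacement of the drift.
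\item In the Appendix we prove a static variance bound.
\end{enumerate}

\section{The dynamical bead model}

\subsection{Set up of the bead process}

For $z=(k,n)$ write $n(z)=n$. A \textit{configuration} is a family $(x_z)_{z\in\Z^2}$ with $x_z\le x_{z'}$ for $z\lhd z'$ and $x_{(k,n)}\to\pm\infty$ as $k\to\pm\infty$. The set of beads determines the labels up to a common shift of $k$. Given a thread $n_*$, the \textit{$n_*$-labelling} is the one for which $x_{(-1,n_*)}\le0<x_{(0,n_*)}$.

Fix $\theta\in(0,\pi)$ and $\gamma=\cos\theta$. Constants may depend on $\theta$ and on the test functions. For $N\ge1$ put
\begin{align*}
\sigma=N\sin^2\theta,\qquad E=2N\sin\theta\cos\theta .
\end{align*}
Take an infinite $GUE$ matrix whose entries have variance $\sigma$. For $n>-N$ let $x^n$ be the vector of ordered eigenvalues of its top left $(N+n)\times(N+n)$ corner, each decreased by $E$, and place these points on thread $n$. As $N\to\infty$ this point process converges weakly to the bead process \cite{AdlerEtAl,NajnudelVirag}. We write $\bP_\gamma$ for the limit, which also fixes the orientation of the axes, and $\bE$ for its expectation. We need two of its properties, see \cite{Boutillier}.

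\begin{itemize}
\item[(\textbf{P1})] Up to reflection of the axes, $\bP_\gamma$ is determinantal with kernel $\mathcal K(n-n',r-r')$, where for $\lambda(\phi)=\gamma+i\phi\sqrt{1-\gamma^2}$,
\begin{align*}
\mathcal K(d,r)=\frac{\mathbf 1(d\ge0)}{2\pi}\int_{|\phi|\le1}e^{-ir\phi}\lambda(\phi)^dd\phi-\frac{\mathbf 1(d<0)}{2\pi}\int_{|\phi|>1}e^{-ir\phi}\lambda(\phi)^dd\phi .
\end{align*}
It is translation invariant, and ergodic under translations along the threads. Each thread is a sine process of density $1/\pi$. In any $n_*$-labelling, finitely many coordinates have a joint density.
\item[(\textbf{P2})] Use the $n_*$-labelling and let $\B$ be a finite set of labels on threads $n<n_*$. Given all other coordinates, $(x_z)_{z\in\B}$ is uniform on the polytope cut out by the interlacing constraints.
\end{itemize}
Property (\textbf{P2}) is inherited from the same property of $GUE$ corners \cite{Baryshnikov}.

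For a function $F$ on $\R^2$ and $0<\e\le1$ define
\begin{align*}
F^\e_z=F(\e x_z,\e n(z)),\qquad \xi^\e(F)=\e\sum_zF_z^\e-\bE\Big[\e\sum_zF_z^\e\Big].
\end{align*}
The seminorm $\|f\|_{1/2}^2=\iint|f(r)-f(r')|^2(r-r')^{-2}drdr'$ is invariant under dilations, and it bounds the variance of a linear statistic of the sine process. By the triangle inequality over threads,
\begin{align}\label{static}
\|\xi^\e(F)\|_2\le\e\sum_n\|F(\cdot,\e n)\|_{1/2}.
\end{align}
For Schwartz $F$ the right side is bounded by a Schwartz seminorm uniformly in $\e$, and it converges to $[F]:=\int\|F(\cdot,v)\|_{1/2}dv$. In particular, for $F$ Schwartz, or Lipschitz with compact support,
\begin{align}\label{lln}
\e^2\sum_zF_z^\e\longrightarrow\frac1\pi\iint F\quad\text{in }L^2(\bP_\gamma).
\end{align}

\subsection{Equilibrium dynamics and time reversal}

We make the following standing assumption.

\begin{defn}[Assumption (\textbf{E})]
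The pair $(X,L)$ is a continuous adapted solution of (\ref{sde}) on some filtered probability space, with $L(0)=0$. At all times $X(s)$ is a configuration, and for each $s$ its set of beads has law $\bP_\gamma$. For every $T>0$ the processes
\begin{align*}
\big(X(s),L(s)\big)_{s\le T}\quad\text{and}\quad\big(X(T-s),L(T)-L(T-s)\big)_{s\le T}
\end{align*}
have the same law, modulo a common shift of the labels.
\end{defn}

In words, $X$ is a reversible solution in equilibrium. When the $L_{zz'}$ are written as local times of the gaps they are limits of occupation times, and the last condition is just reversibility of $X$. For the construction of the equilibrium dynamics we refer to \cite{CGT}. We use nothing about it beyond (\textbf{E}), not even uniqueness or the Markov property. We take the $0$-labelling at time zero, and write $h_s$ for the height function of $X(s)$.

By a \textit{local vector field} $\bb=(b_z)$ we mean the sum, over all shifts of the labels, of a field with finitely many non-zero components, each a smooth compactly supported function of finitely many coordinates. An example is $b_z=\varphi^\e_z$ with $\varphi\in C_c^\infty(\R^2)$. By Dini's theorem only finitely many shifts contribute along the path of $X$ in a bounded time interval. Write $|\bb|^2=\sum b_z^2$ and $\dv\bb=\sum\partial_zb_z$. The Stratonovich integral $I^\bb_s=\sum_z\int_0^sb_z(X)\circ dX_z$ splits as $I^\bb=M^\bb+J^\bb$, where
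\begin{align}\label{MJ}
M^\bb_s=\sum_z\int_0^sb_z\,dB_z,\qquad
J^\bb_s=\frac12\int_0^s\dv\bb\,ds'+\sum_{z\lhd z'}\int_0^s(b_{z'}-b_z)\,dL_{zz'} .
\end{align}

\begin{lem}\label{Reversal}
Assume (\textbf{E}). For every local vector field,
\begin{align*}
\E\sup_{s\le T}\big(|I_s^\bb|^2+|J_s^\bb|^2\big)\le CT\,\bE|\bb|^2,\qquad
\E|I^\bb_s-I^\bb_{s'}|^4\le C|s-s'|^2\,\bE|\bb|^4 .
\end{align*}
\end{lem}
\begin{proof}
Let $\hat M$ be the functional $M^\bb$ of the process reversed at $T$, and put $\tilde M_s=\hat M_T-\hat M_{T-s}$. The integral $I^\bb$ is a limit in probability of trapezoidal sums, so its increments change sign under reversal. The increments of $J^\bb$ do not change. Hence $-I^\bb=\tilde M+J^\bb$, and so
\begin{align*}
2I^\bb=M^\bb-\tilde M,\qquad 2J^\bb=-M^\bb-\tilde M .
\end{align*}
By (\textbf{E}), $\hat M$ has the law of $M^\bb$, which is a martingale with bracket $\int|\bb|^2ds$. The Burkholder-Davis-Gundy inequality gives both bounds.
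\end{proof}

For $\varphi\in C_c^\infty(\R^2)$ define the rescaled height by
\begin{align*}
h^\e_t(\varphi)=\e^2\sum_n\int\varphi(\e r,\e n)\big(h_{t/\e^2}(r,n)-\E h_0(r,n)\big)dr ,
\end{align*}
and let $\xi_t^\e(F)$ denote $\xi^\e(F)$ evaluated at $X(t/\e^2)$. Integration by parts in $r$ gives $h^\e_t(\partial_uF)=\xi^\e_t(F)$. Moreover,
\begin{align}\label{increment}
h_t^\e(\varphi)-h_0^\e(\varphi)=I^\bb_{t/\e^2}\quad\text{for }b_z=\e^2\varphi_z^\e .
\end{align}
For this field (\ref{lln}) shows that $\e^{-2}\bE|\bb|^2\to\|\varphi\|_{L^2}^2/\pi$ and that $\e^{-4}\bE|\bb|^4$ is bounded.

\subsection{Integration by parts and the main theorem}

Let $v_0>0$ and $n_*=\lceil v_0/\e\rceil$. Call $\Phi$ \textit{admissible} if it is a bounded Lipschitz function of finitely many coordinates $x_z$ with $n(z)\le n_*$, in the $n_*$-labelling. Put $|\nabla\Phi|_1=\sum_{n(z)<n_*}|\partial_z\Phi|$. The following static statement is the core of the paper. It is proven in Section 3.

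\begin{prop}\label{IBP}
Let $F\in C_c^\infty(\R\times(-v_0,v_0))$. There is $\kappa(\e)$, tending to $0$ as $\e\to0$, such that for every admissible $\Phi$,
\begin{align}\label{ibp}
\Big|\bE\Big[\sum_z(\partial_uF)^\e_z\,\partial_z\Phi\Big]+\bE\big[\xi^\e(\A F)\Phi\big]\Big|\le\kappa(\e)\Big(\|\Phi\|_2+\big\||\nabla\Phi|_1\big\|_2\Big).
\end{align}
\end{prop}

Its dynamical consequence, proven in Section 4, is the Boltzmann-Gibbs principle. Let
\begin{align*}
M^\e_t(F)=\e^2\sum_z\int_0^{t/\e^2}(\partial_uF)^\e_z\,dB_z .
\end{align*}

\begin{prop}\label{BG}
Assume (\textbf{E}). For $F\in C_c^\infty(\R^2)$ and $T>0$, as $\e\to0$,
\begin{align*}
\E\sup_{t\le T}\Big|\xi_t^\e(F)-\xi_0^\e(F)-\frac12\int_0^t\xi^\e_s(\A F)ds-M_t^\e(F)\Big|^2\longrightarrow0 .
\end{align*}
\end{prop}

Write $\mathsf P_t=e^{t\A/2}$. The stationary solution of (\ref{she}) is defined as follows. The field $\mathsf h_0$ is the centred Gaussian field, indexed by Schwartz functions of integral zero, with covariance $\pi^{-1}\langle\varphi,(-\A)^{-1}\varphi'\rangle$. It is a Gaussian free field modulo constants. For any Schwartz $\psi$, and with $W$ independent of $\mathsf h_0$,
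\begin{align*}
\mathsf h_t(\psi)-\mathsf h_0(\psi)=\mathsf h_0(\mathsf P_t\psi-\psi)+\pi^{-1/2}\int_0^t\langle\mathsf P_{t-s}\psi,dW_s\rangle .
\end{align*}
We can now state the main result.

\begin{thm}\label{Main}
Let $\gamma\in(-1,1)$ and assume (\textbf{E}). Let $\varphi_1,\dots,\varphi_m$ and $\psi_1,\dots,\psi_m$ belong to $C_c^\infty(\R^2)$, with $\iint\varphi_i=0$. Then, as $\e\to0$,
\begin{align*}
\Big(h_0^\e(\varphi_i),\ \big(h_t^\e(\psi_i)-h_0^\e(\psi_i)\big)_{t\le T}\Big)_{i\le m}\Longrightarrow
\Big(\mathsf h_0(\varphi_i),\ \big(\mathsf h_t(\psi_i)-\mathsf h_0(\psi_i)\big)_{t\le T}\Big)_{i\le m}
\end{align*}
in law in $\R^m\times C([0,T];\R^m)$.
\end{thm}

\begin{proof}
The processes are tight by (\ref{increment}), Lemma \ref{Reversal} and Kolmogorov's criterion. It remains to identify the finite dimensional distributions. We begin with those of $\xi^\e$.

At a fixed time, the $L^2$ norm of each term in Proposition \ref{BG} is bounded by a Schwartz seminorm of $F$, uniformly in $\e$. By density the proposition extends, at fixed times, to Schwartz $F$. In the same way Lemma \ref{Reversal} bounds $\|\xi^\e_t(F)-\xi^\e_s(F)\|_2$ by $|t-s|^{1/2}$ times a Schwartz seminorm.

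Fix $t$, put $F_s=\mathsf P_{t-s}F$ and take a partition $(s_i)$ of $[0,t]$ of mesh $\delta$. Since $\partial_sF_s=-\frac12\A F_s$, we have, up to an error that tends to $0$ in $L^2$,
\begin{align*}
\xi^\e_{s_{i+1}}(F_{s_{i+1}})-\xi^\e_{s_i}(F_{s_i})={}&\big(M^\e_{s_{i+1}}-M^\e_{s_i}\big)(F_{s_i})\\
&+\frac12\int_{s_i}^{s_{i+1}}\big(\xi^\e_s(\A F_{s_i})-\xi^\e_{s_{i+1}}(\A F_s)\big)ds .
\end{align*}
The integrand has $L^2$ norm at most $C\delta^{1/2}$. Summing over $i$ gives
\begin{align}\label{mild}
\limsup_{\e\to0}\Big\|\xi^\e_t(F)-\xi^\e_0(\mathsf P_tF)-\sum_i\big(M^\e_{s_{i+1}}-M^\e_{s_i}\big)(F_{s_i})\Big\|_2\le C\delta^{1/2}.
\end{align}
By (\ref{lln}), the bracket of $M^\e(F)$ and $M^\e(F')$ at time $t$ converges in $L^2$ to the constant $\pi^{-1}t\langle\partial_uF,\partial_uF'\rangle$. By the martingale central limit theorem, applied conditionally on the initial configuration, finitely many of these martingales converge jointly to $\pi^{-1/2}\langle\partial_uF,W_t\rangle$, and are asymptotically independent of $X(0)$.

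The law at time zero also follows from (\ref{mild}). By the scaling of the heat kernel and Minkowski's inequality, $[\mathsf P_tF]\le Ct^{-1/2}\|F\|_{L^1}$. Also, $\xi^\e_t(F)$ has the law of $\xi^\e_0(F)$. Use (\ref{static}) and let $\e\to0$, then $\delta\to0$, then $t\to\infty$. We find that $\xi^\e_0(F)$ converges to a centred Gaussian variable with variance
\begin{align*}
\frac1\pi\int_0^\infty\|\partial_u\mathsf P_sF\|_{L^2}^2ds=\frac1\pi\langle\partial_uF,(-\A)^{-1}\partial_uF\rangle .
\end{align*}
By linearity in $F$ this convergence is joint. Returning to (\ref{mild}), the finite dimensional distributions of $\xi^\e_t(F)$ converge to those of $\mathsf h_t(\partial_uF)$. This proves the theorem for test functions whose integral in $u$ vanishes for every $v$.

For a general $\varphi\in C_c^\infty(\R^2)$, fix $p\in C_c^\infty(\R)$ of integral one and put
\begin{align}\label{spread}
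\varphi_R(u,v)=R^{-1}p(u/R)\,\bar\varphi(v),\qquad\bar\varphi(v)=\int\varphi(u,v)du .
\end{align}
The case just proven applies to $\varphi-\varphi_R$. Since $\|\varphi_R\|_{L^2}^2\le C/R$, Lemma \ref{Reversal} gives $\limsup_\e\|h^\e_t(\varphi_R)-h_0^\e(\varphi_R)\|_2^2\le Ct/R$. If $\iint\varphi=0$, Lemma \ref{Vertical} in the Appendix gives $\limsup_\e\|h_0^\e(\varphi_R)\|_2^2\le C/R$. The same two bounds hold for $\mathsf h$, by Fourier transform. Letting $R\to\infty$ completes the proof.
\end{proof}

\section{Two-level construction}

Throughout this section we work with the $GUE$ corners process of Section 2.1, and $\E$ is its expectation. The limit $N\to\infty$ is always taken with $\e$ fixed.

\subsection{Consecutive levels of the corners process}

Fix $n$ and write $y=x^n$, $x=x^{n+1}$ and $d=N+n$. Let
\begin{align*}
Q(Z)=\prod_{j=1}^d(Z-y_j),\qquad P(Z)=\prod_{i=1}^{d+1}(Z-x_i),
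\end{align*}
let $\Delta$ be the Vandermonde determinant, and let $\F_n$ be generated by the threads with index at most $n$. We use three known facts. The first two can be found in \cite{Baryshnikov,ForresterRains}.

\begin{itemize}
\item[(\textbf{G1})] Given the threads with index at least $n+1$, the law of $y$ is the interlacing kernel
\begin{align*}
\Lambda(x,dy)=d!\,\frac{\Delta(y)}{\Delta(x)}\mathbf 1(x_1<y_1<x_2<\dots<y_d<x_{d+1})\,dy .
\end{align*}
Equivalently, $Q(Z)/P(Z)=\sum_iw_i/(Z-x_i)$, where $w=w^n$ is uniform on the simplex and independent of those threads.
\item[(\textbf{G2})] There are standard exponential variables $\beta_j=\beta^n_j$ and a centred Gaussian variable $\mathfrak d$ of variance $\sigma$, independent of each other and of $\F_n$, with
\begin{align*}
\frac{P(Z)}{\sigma Q(Z)}=\frac{Z+E-\mathfrak d}{\sigma}-\sum_j\frac{\beta_j}{Z-y_j}.
\end{align*}
In particular $\sigma\beta_j=-P(y_j)/Q'(y_j)$.
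\item[(\textbf{G3})] Let $\mathsf s_M$ be the Stieltjes transform of the empirical spectral measure of an $M\times M$ $GUE$ matrix, scaled so that the limit is the semicircle law on $[-2,2]$. Let $\mathsf s$ be the Stieltjes transform of that law. For $p\ge1$ and a compact $J\subset(-2,2)$ there are $C,\eta_0>0$ such that $\|\mathsf s_M(z)-\mathsf s(z)\|_p\le C/(M\operatorname{Im}z)$ whenever $\operatorname{Re}z\in J$ and $M^{-1}\le\operatorname{Im}z\le\eta_0$. This is a special case of the local law of Bourgade, Mody and Pain \cite[Theorem 1.1]{BMP}.
\end{itemize}

\subsection{Intertwining of flows}

Define the $d\times(d+1)$ matrix $c=c^n$ by
\begin{align*}
c_{ji}=\frac{\sigma\beta_jw_i}{(x_i-y_j)^2}.
\end{align*}

\begin{lem}\label{Intertwining}
Regard $y$ as a function of $x$ and $w$. Then $\partial y_j/\partial x_i=c_{ji}$, and so the intertwining (\ref{introinter}) holds. The rows of $c$ sum to $1$ and its columns sum to at most $1$. Moreover, for non-real $Z$,
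\begin{align}\label{cresolvent}
\sum_i\frac{c_{ji}}{Z-x_i}=\frac1{Z-y_j}+\frac{\beta_j}{(Z-y_j)^2}\,\frac{\sigma Q(Z)}{P(Z)} .
\end{align}
\end{lem}
\begin{proof}
Evaluating $Q/P$ and its derivative at $y_j$ gives
\begin{align}\label{roots}
\sum_i\frac{w_i}{y_j-x_i}=0,\qquad\sum_i\frac{w_i}{(y_j-x_i)^2}=\frac1{\sigma\beta_j}.
\end{align}
The second identity says that the rows sum to one. Differentiating the first gives $\partial y_j/\partial x_i=c_{ji}$. Since the law of $w$ does not depend on $x$, (\ref{introinter}) is the chain rule. Comparing coefficients in $Q=P\sum_iw_i/(Z-x_i)$ gives $\sum_jy_j=\sum_i(1-w_i)x_i$, so column $i$ sums to $1-w_i$. Finally, (\ref{cresolvent}) follows from (\ref{roots}) and the identity
\begin{align*}
\frac1{(Z-x)(x-y)^2}=\frac1{(Z-y)(x-y)^2}+\frac1{(Z-y)^2}\Big(\frac1{Z-x}+\frac1{x-y}\Big).
\end{align*}
\end{proof}

In particular $c^n$ is a contraction in every $\ell^p$ norm, $1\le p\le\infty$. For $m\le n$ put $q^{m,n}=c^mc^{m+1}\cdots c^{n-1}$, with $q^{n,n}$ the identity. This matrix is $\F_n$-measurable, and it carries a vector field on thread $n$ down to thread $m$.

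A field on thread $n$ that is proportional to $\beta_j$ vanishes on contact with thread $n+1$. It can therefore be used as a source. We write $\nabla_m$ for the gradient in the coordinates of thread $m$.

\begin{lem}\label{Source}
Let $\psi$ be smooth and bounded with bounded derivative, and put $s_j=\beta_j\psi(y_j)$. Let $\Phi$ be bounded and measurable, and $C^1$ with bounded derivatives in the threads of index at most $n$. Then
\begin{align*}
\E\Big[\sum_{m\le n}(q^{m,n}s)\cdot\nabla_m\Phi\Big]=\E\big[S_n(\psi)\Phi\big],\qquad S_n(\psi)=\frac1\sigma\sum_j\frac{(P\psi)'(y_j)}{Q'(y_j)} .
\end{align*}
For $\psi(r)=(Z-r)^{-1}$ we have $S_n(\psi)=\sigma^{-1}\big(P(Z)Q'(Z)/Q(Z)^2-d\big)$.
\end{lem}
\begin{proof}
Condition on the threads with index at least $n+1$. By (\textbf{G1}), the threads below $n$ are functions of $y$ and of the independent weights $w^{n-1},w^{n-2},\dots$. Let $\bar\Phi(y)$ be the average of $\Phi$ over these weights. By repeated use of Lemma \ref{Intertwining}, the conditional expectation of the left side is $\int s\cdot\nabla\bar\Phi\,\Lambda(x,dy)$. Now,
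\begin{align*}
\Delta(y)s_j=-\frac1\sigma\,\frac{\Delta(y)}{Q'(y_j)}\,P(y_j)\psi(y_j).
\end{align*}
The ratio $\Delta(y)/Q'(y_j)$ does not depend on $y_j$, and $P$ vanishes at both ends of the interval $(x_j,x_{j+1})$. Integration by parts in $y_j$ gives the first claim.

For the second, $(P\psi)'=P'\psi+P\psi^2$. Expanding $P'/Q$ and $P/Q$ in partial fractions gives
\begin{align*}
\sum_j\frac{P'(y_j)}{Q'(y_j)(Z-y_j)}=\frac{P'}{Q}(Z)-(d+1),\qquad
\sum_j\frac{P(y_j)}{Q'(y_j)(Z-y_j)^2}=1-\Big(\frac PQ\Big)'(Z),
\end{align*}
and it remains to add these.
\end{proof}

\subsection{Concatenating two-level flows}

Let $\omega=e^{-i\theta}\sin\theta$, so that
\begin{align}\label{Aomega}
\A=|\omega|^{-2}(\partial_v+\omega\partial_u)(\partial_v+\bar\omega\partial_u),\qquad E/\sigma=1/\omega+1/\bar\omega .
\end{align}
For $\zeta$ in the upper half plane put $g_\zeta(r)=(\zeta-\e r)^{-1}$ and
\begin{align*}
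G_n(\zeta)=\e\sum_jg_\zeta(x^n_j)=\frac{Q'}{Q}(\zeta/\e),\qquad
R_n(\zeta)=\frac{P}{\sigma Q}(\zeta/\e),\qquad T_n=R_nG_n .
\end{align*}
Primes on these functions denote derivatives in $\zeta$. We write $Y=O(\e^s)$ if, for every $p<\infty$ and all small $\e$, we have $\limsup_N\sup\|Y\|_p\le C_p\e^s$. The supremum is over $|n|\le n_*$ and over $\zeta$ in any given compact subset of the upper half plane. By Cauchy's formula, such a bound on a holomorphic function of $\zeta$ passes to its derivatives.

Rescaling (\textbf{G3}) gives
\begin{align}\label{Gbound}
\limsup_N\|G_n(\zeta)-1/\bar\omega\|_p\le C_p\,\e/\operatorname{Im}\zeta,
\end{align}
so $G_n-1/\bar\omega=O(\e)$. Since $\e\sum_j|g_\zeta(x_j^n)|^2=|\operatorname{Im}G_n|/\operatorname{Im}\zeta$, it follows that
\begin{align}\label{gsum}
\sum_j|g_\zeta(x^n_j)|^p=O(\e^{-1})\quad\text{for }p\ge2 .
\end{align}
Put $\rho_n=R_n-1/\omega$ and $\mu_n=\e\sum_j(\beta^n_j-1)g_\zeta(x_j^n)$. By (\textbf{G2}), (\ref{Aomega}), (\ref{gsum}) and the Marcinkiewicz-Zygmund inequality given $\F_n$,
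\begin{align}\label{Rbound}
\mu_n=O(\e^{1/2}),\qquad\rho_n=-\mu_n+O(\e).
\end{align}

Now fix $a\in C_c^\infty(-v_0,v_0)$ and write $a_n=a(\e n)$. We build a field whose value at the bead $x_j^n$ is close to $a_ng_\zeta(x_j^n)$. Put
\begin{align*}
\psi^n=(a_n-a_{n+1})g_\zeta-\e\,\omega\,a_{n+1}g_\zeta^2 .
\end{align*}
Set $V^n=0$ for $n\ge n_*$, and going down define
\begin{align*}
V^n_j=(c^nV^{n+1})_j+\beta_j^n\psi^n(x^n_j).
\end{align*}
Let $\Phi$ be as in Lemma \ref{Source} with $n=n_*-1$. We sum that lemma over $n$, noting that $g_\zeta^2=-\partial_\zeta g_\zeta$, and obtain the exact identity
\begin{align}\label{exact}
\E\Big[\sum_{n<n_*}V^n\cdot\nabla_n\Phi\Big]=\E\big[\Sigma(\zeta)\Phi\big],
\end{align}
where
\begin{align*}
\Sigma(\zeta)=\sum_n\Big(\frac{a_n-a_{n+1}}{\e}\Big(T_n-\frac{N+n}\sigma\Big)+\omega\,a_{n+1}T_n'\Big).
\end{align*}
The next two lemmas estimate the two sides of (\ref{exact}).

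\begin{lem}\label{Uniform}
Let $e^n_j=V^n_j-a_ng_\zeta(x^n_j)$. Then, locally uniformly in $\zeta$,
\begin{align*}
\limsup_N\Big\|\sup_{n,j}|e^n_j|\Big\|_2\le C\e^{1/4}.
\end{align*}
\end{lem}
\begin{proof}
By (\ref{cresolvent}), $e^n=c^ne^{n+1}+\lambda^n+\nu^n$, where
\begin{align*}
\lambda^n_j=(\beta_j^n-1)(a_n-a_{n+1})g_\zeta(x_j^n),\qquad
\nu^n_j=a_{n+1}\,\e\beta_j^ng_\zeta(x_j^n)^2\Big(\frac1{R_n}-\omega\Big).
\end{align*}
Hence $e^m=\sum_{n\ge m}q^{m,n}(\lambda^n+\nu^n)$. Only $-n_*\le n<n_*$ contribute. Below thread $-n_*$ the supremum norm of $e^m$ cannot grow as $m$ decreases, so we may assume $|m|\le n_*$.

For fixed $m$ and $j$, the variables $(q^{m,n}\lambda^n)_j$ are martingale differences in $n$. This is because $q^{m,n}$ is $\F_n$-measurable and $\beta^n$ is independent of $\F_n$. We apply the inequalities of Burkholder and H\"older, sum over $j$, and use that $q^{m,n}$ contracts $\ell^8$. For large $N$ this gives
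\begin{align*}
\E\Big\|\sum_nq^{m,n}\lambda^n\Big\|_{\ell^8}^8\le C\e^{-3}\sum_n\E\|\lambda^n\|_{\ell^8}^8\le C\e^{-3}\cdot\e^{-1}\cdot\e^{7}=C\e^3,
\end{align*}
by (\ref{gsum}). Summing over the $O(1/\e)$ values of $m$ shows that the supremum of this part has $L^8$ norm at most $C\e^{1/4}$.

We turn to $\nu^n$. If $|\omega\rho_n|\le1/2$ then $|1/R_n-\omega|\le C|\rho_n|$. In all cases, (\ref{cresolvent}) and the fact that $c^n$ is stochastic give $|\e\beta_j^ng_\zeta(x_j^n)^2/R_n|\le2\|g_\zeta\|_\infty$. Therefore
\begin{align*}
\|\nu^n\|_{\ell^\infty}\le C\e|\rho_n|\max_j\beta_j^n|g_\zeta(x_j^n)|^2+C\,\mathbf 1(|\omega\rho_n|>1/2).
\end{align*}
By (\ref{gsum}) the maximum has $L^4$ norm at most $C\e^{-1/4}$. With (\ref{Rbound}), the right side has $L^2$ norm at most $C\e^{5/4}$. We sum over $n$ and use that $q^{m,n}$ contracts $\ell^\infty$.
\end{proof}

\begin{lem}\label{Divergence}
Let $F(u,v)=a(v)(\zeta-u)^{-2}$. Then
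\begin{align*}
\limsup_N\Big\|\Sigma''(\zeta)+\e\sum_z(\A F)^\e_z\Big\|_2\le C\e^{1/2}.
\end{align*}
\end{lem}
\begin{proof}
We first show that, for bounded deterministic $\alpha_n$ supported on $|n|\le n_*$,
\begin{align}\label{linear}
\sum_n\alpha_nT_n'=\frac1{|\omega|^2}\sum_n\alpha_n\Big(\frac{G_{n+1}-G_n}\e+\bar\omega\,G_n'\Big)+O(\e^{1/2}).
\end{align}
By (\ref{Gbound}) and (\ref{Rbound}), $T_n'=R_n'/\bar\omega+G_n'/\omega+O(\e^{3/2})$. Also $(G_{n+1}-G_n)/\e=R_n'/R_n$. So it suffices to prove that $\sum_n\alpha_n(R_n'/R_n-\omega R_n')=O(\e^{1/2})$.

The ratio $R_n'/R_n=\sum_ig_\zeta(x_i^{n+1})-\sum_jg_\zeta(x_j^n)$ is bounded by a deterministic constant, since the two threads interlace and $g_\zeta$ has bounded variation. From $\omega R_n=1+\omega\rho_n$ we get
\begin{align*}
\frac{R_n'}{R_n}=\omega R_n'\big(1-\omega\rho_n+(\omega\rho_n)^2\big)-(\omega\rho_n)^3\frac{R_n'}{R_n}
=\omega R_n'-\frac{\omega^2}2(\mu_n^2)'+O(\e^{3/2}).
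\end{align*}
Now $\E[\mu_n^2\mid\F_n]=\e^2\sum_jg_\zeta(x_j^n)^2=-\e G_n'=O(\e^2)$. The variables $\mu_n^2-\E[\mu_n^2\mid\F_n]$ are martingale differences of size $O(\e)$. Hence $\sum_n\alpha_n\mu_n^2=O(\e^{1/2})$, and the same holds for its derivative. This proves (\ref{linear}).

We have $\Sigma''=\sum_n\big(\e^{-1}(a_n-a_{n+1})T_n''+\omega a_{n+1}T_n'''\big)$. Insert the first and second derivatives of (\ref{linear}) and sum by parts in $n$. All derivatives of $G_n$ are $O(\e)$, so replacing difference quotients of $a$ by derivatives costs $O(\e)$. We obtain
\begin{align*}
\Sigma''=\frac1{|\omega|^2}\sum_n\Big(a''(\e n)G_n'-(\omega+\bar\omega)a'(\e n)G_n''+|\omega|^2a(\e n)G_n'''\Big)+O(\e^{1/2}).
\end{align*}
For $f(u)=(\zeta-u)^{-2}$, the quantities $G_n'$, $G_n''$ and $G_n'''$ are the sums over thread $n$ of $-\e f$, $\e f'$ and $-\e f''$, evaluated at $\e x_j^n$. The claim follows from (\ref{Aomega}).
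\end{proof}

\subsection{Passage to the bead process}

\begin{proof}[Proof of Proposition \ref{IBP}]
First let $F(u,v)=a(v)(\zeta-u)^{-2}$ with $\operatorname{Im}\zeta>0$, and let $\Phi$ be admissible and $C^1$. The $n_*$-labelling makes sense for the corners process, and it is determined by thread $n_*$. So is the event that all beads on which $\Phi$ depends exist. The probability of this event tends to one, and outside it we set $\Phi=0$. Thus (\ref{exact}) applies to $\Phi$.

Differentiate (\ref{exact}) twice in $\zeta$, and note that $\partial_\zeta^2\big(a(v)(\zeta-u)^{-1}\big)=\partial_uF$. By Cauchy's formula, Lemma \ref{Uniform} also holds for $\partial_\zeta^2e^n_j$. Together with Lemma \ref{Divergence} this gives
\begin{align*}
\Big|\E\Big[\sum_z(\partial_uF)_z^\e\partial_z\Phi\Big]+\E\Big[\Phi\,\e\sum_z(\A F)_z^\e\Big]\Big|\le\big(C\e^{1/4}+o_N(1)\big)\Big(\|\Phi\|_2+\big\||\nabla\Phi|_1\big\|_2\Big).
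\end{align*}

Let $N\to\infty$. The labelled coordinates are $\bP_\gamma$-almost surely continuous functions of the point configuration, so they converge in law, jointly with all compactly supported linear statistics. The latter are uniformly integrable by (\ref{gsum}). For the tails we have $|\A F|\le C(1+u^2)^{-1}$ and
\begin{align*}
\e\sum_{j:\,|\e x^n_j|>\ell}(\e x_j^n)^{-2}\le\frac2\ell\,|G_n(i\ell)| .
\end{align*}
By (\ref{Gbound}) this is negligible as $\ell\to\infty$. Since $\int\A F(u,v)du=0$ for every $v$, the limiting statistic is centred. We obtain (\ref{ibp}) with $\kappa(\e)=C\e^{1/4}$. It extends to all admissible $\Phi$ by mollification, since the coordinates have a density. The case $\operatorname{Im}\zeta<0$ follows by complex conjugation.

It remains to approximate a general $F$. By (\ref{static}) and Sobolev's inequality, changing $F$ by a function $H$ supported in $|v|<v_0$ changes the left side of (\ref{ibp}) by at most
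\begin{align*}
C\sup_v\sum_{j\le2}\|\partial_v^jH(\cdot,v)\|_{H^3(\R)}\,\Big(\|\Phi\|_2+\big\||\nabla\Phi|_1\big\|_2\Big),
\end{align*}
uniformly in $\e$. In this norm of $H$, the function $F$ is a limit of finite sums of products $a(v)f(u)$ with $a\in C_c^\infty(-v_0,v_0)$ and $f\in C_c^\infty(\R)$. Finally, the functions $(\zeta-u)^{-2}$, $\zeta\notin\R$, span a dense subspace of $H^3(\R)$. Indeed, if $\phi\in H^{-3}$ annihilates them all, then $k\hat\phi(k)$ has zero Laplace transform on each half line, so $\phi=0$.
\end{proof}

\section{Reflecting SDEs and replacement of the drift}

The fields of Section 3 involve all lower threads and are only close to their target in the supremum norm. We now deduce the existence of local fields that are close to it in mean square. Fix $F\in C_c^\infty(\R\times(-v_0,v_0))$ and use the $n_*$-labelling.

\subsection{Reflecting Brownian motion in a box}

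For $K\ge1$ let $\B=\{(k,n):|k|\le K,\ |n|<n_*\}$, and let $\B^+$ consist of $\B$ and its neighbours for $\lhd$. Let $O\subset\R^{\B^+}$ be the open convex set on which $x_z<x_{z'}$ for all $z\lhd z'$ with at least one of $z,z'$ in $\B$.

Starting from $x\in O$, freeze the coordinates outside $\B$ and let those in $\B$ solve (\ref{sde}). This is Brownian motion with normal reflection in a bounded convex polytope. It has a unique strong solution \cite{Tanaka}, and it is the diffusion associated with the form $\frac12\int|\nabla\Phi|^2$ on the space $H^1$ of the polytope \cite{BassHsu}. Write $\mathcal P_s$ for its semigroup. By (\textbf{P2}) it is self-adjoint for the law of $(x_z)_{z\in\B^+}$ under $\bP_\gamma$. After speeding up time by $\e^{-2}$ its Dirichlet form is
\begin{align*}
\mathcal E(\Phi,\Psi)=\frac1{2\e^2}\bE\big[\nabla_\B\Phi\cdot\nabla_\B\Psi\big],
\end{align*}
and we write $\mathcal L$ for the corresponding generator.

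\begin{lem}\label{Gradient}
Let $\Psi$ be a function of $(x_z)_{z\in\B}$ which is bounded along with its first two derivatives. Then $U=(1-\mathcal L)^{-1}\Psi=\int_0^\infty e^{-s}\mathcal P_{s/\e^2}\Psi\,ds$ is admissible, and
\begin{align*}
\big\||\nabla U|_1\big\|_2\le\big\||\nabla\Psi|_1\big\|_2 .
\end{align*}
\end{lem}

The point is that $|\nabla U|_1$ includes derivatives in frozen coordinates.

\begin{proof}
Run two solutions $X,X'$ from $x,x'\in O$ with the same Brownian motions. Put $\delta=\max_{z\in\B^+}|x_z-x_z'|$ and $D_z=(X_z-X_z'-\delta)_+$. The processes $D_z$ have finite variation, and they vanish for frozen $z$. We have
\begin{align*}
d\sum_zD_z^2=2\sum_{z\lhd z'}(D_{z'}-D_z)(dL_{zz'}-dL'_{zz'}).
\end{align*}
When $L_{zz'}$ increases, $X_z=X_{z'}$ and $X'_z\le X'_{z'}$, so $D_{z'}\le D_z$. When $L'_{zz'}$ increases the opposite inequality holds. Hence all the $D_z$ stay zero. By symmetry, $\max_z|X_z(s)-X_z'(s)|\le\delta$ for all $s$.

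It follows that $U$ is Lipschitz on $O$, so it has a bounded Lipschitz extension. It also follows that, at points of differentiability,
\begin{align*}
\sum_{z\in\B^+}|\partial_zU|\le\int_0^\infty e^{-s}\mathcal P_{s/\e^2}|\nabla\Psi|_1\,ds .
\end{align*}
We conclude because $\mathcal P_s$ is a contraction in $L^2$.
\end{proof}

\subsection{Local vector fields}

Write $\xi=\xi^\e(F)$ and $\Xi=\frac12\xi^\e(\A F)$. The gradient of $\xi$ is the local vector field $\partial_z\xi=\e^2(\partial_uF)_z^\e$.

\begin{lem}\label{Local}
For each $\e$ there is a local vector field $\bb$ such that $b_z=b_{z'}=0$ whenever $z\lhd z'$ and $x_z=x_{z'}$, and such that as $\e\to0$,
\begin{align*}
\e^{-2}\bE|\nabla\xi-\bb|^2+\bE\Big(\frac1{2\e^2}\dv\bb-\Xi\Big)^2\longrightarrow0 .
\end{align*}
\end{lem}
\begin{proof}
Let $\xi_K$ and $\Xi_K$ be obtained from $\xi$ and $\Xi$ by keeping only the beads with labels in $\B$, with the same centring constants. Fix $\e$ and let $K\to\infty$. The probability that the support of $F$ contains a rescaled bead with label outside $\B$ tends to zero. By dominated convergence $\xi_K\to\xi$, $\Xi_K\to\Xi$ and $\nabla\xi_K\to\nabla\xi$ in $L^2$. We take $K=K(\e)$ so large that this probability and these three errors are at most $\e^2$.

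Put $U=(1-\mathcal L)^{-1}(\xi_K-\Xi_K)$ and $\Phi=\xi_K-U$. By Lemma \ref{Gradient} and (\ref{lln}), $\Phi$ is admissible, and $\|\Phi\|_2$ and $\||\nabla\Phi|_1\|_2$ are bounded uniformly in $\e$. The weak form of the equation for $U$ gives
\begin{align*}
\bE\Phi^2+\mathcal E(\Phi,\Phi)=\mathcal E(\xi_K,\Phi)+\bE[\Xi_K\Phi]
=\frac12\bE\Big[\sum_{z\in\B}(\partial_uF)^\e_z\partial_z\Phi\Big]+\bE[\Xi_K\Phi].
\end{align*}
By the choice of $K$ and Proposition \ref{IBP}, the right side tends to zero. Since $\mathcal LU=\Xi_K-\Phi$, we have shown that
\begin{align}\label{Ugood}
\e^{-2}\bE|\nabla\xi-\nabla_\B U|^2+\bE(\mathcal LU-\Xi)^2\longrightarrow0 .
\end{align}

It remains to smooth the field $\nabla_\B U$, with $\e$ fixed. Let
\begin{align*}
O'=O\cap\{x_{(-1,n_*)}<0<x_{(0,n_*)}\},
\end{align*}
and consider fields $(b_z)_{z\in\B}$ with components in $C_c^\infty(O')$. Summing such a field over shifts of the labels gives a local vector field that vanishes at contacts, and only the $n_*$-labelling contributes to the sum. We claim that $(\nabla_\B U,2\e^2\mathcal LU)$ lies in the $L^2$ closure of the pairs $(\bb,\dv\bb)$.

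Suppose that a square integrable pair $(\mathbf a,\Theta)$ of functions of $(x_z)_{z\in\B^+}$ satisfies $\bE[\mathbf a\cdot\bb+\Theta\dv\bb]=0$ for all such $\bb$. Take $\bb$ to be the product of a function of the frozen coordinates and a field depending on the others, both with small support. By (\textbf{P2}), for almost every value of the frozen coordinates, $\Theta$ has weak gradient $\mathbf a$ in the interior of the polytope. Thus $\Theta$ is in the domain of $\mathcal E$, and
\begin{align*}
\bE\big[\mathbf a\cdot\nabla_\B U+2\e^2\,\Theta\,\mathcal LU\big]=2\e^2\big(\mathcal E(\Theta,U)+\bE[\Theta\,\mathcal LU]\big)=0 .
\end{align*}
This proves the claim, and with (\ref{Ugood}) the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{BG}]
Let $\bb$ be as in Lemma \ref{Local}. It vanishes at contacts, so by (\ref{MJ}) the process $J^\bb$ has no collision terms:
\begin{align*}
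J^\bb_{t/\e^2}=\int_0^t\frac1{2\e^2}\dv\bb\,\big(X(s/\e^2)\big)\,ds .
\end{align*}
By It\^o's formula $\xi^\e_t(F)-\xi^\e_0(F)-M^\e_t(F)=J^{\nabla\xi}_{t/\e^2}$. The quantity to be estimated therefore equals
\begin{align*}
J^{\nabla\xi-\bb}_{t/\e^2}+\int_0^t\Big(\frac1{2\e^2}\dv\bb-\Xi\Big)\big(X(s/\e^2)\big)\,ds .
\end{align*}
We apply Lemma \ref{Reversal} to the first term and the Cauchy-Schwarz inequality to the second. The second moment of the supremum over $t\le T$ is at most
\begin{align*}
CT\e^{-2}\bE|\nabla\xi-\bb|^2+2T^2\,\bE\Big(\frac1{2\e^2}\dv\bb-\Xi\Big)^2,
\end{align*}
which tends to zero.
\end{proof}

\section{Appendix}

We prove here the static bound used at the end of the proof of Theorem \ref{Main}.

\begin{lem}\label{Vertical}
Let $\varphi\in C_c^\infty(\R^2)$ have integral zero, and define $\varphi_R$ by (\ref{spread}). Then $\limsup_{\e\to0}\|h_0^\e(\varphi_R)\|_2^2\le C/R$ for $R\ge1$.
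\end{lem}
\begin{proof}
Consider the covariance of the point measures on two threads at distance $d\ge0$. By (\textbf{P1}), its Fourier transform along the threads is, up to reflections,
\begin{align*}
\frac1{2\pi}\int_{|\phi|\le1<|\phi+k|}\varrho^d\,d\phi,\qquad\varrho=\frac{\lambda(\phi)}{\lambda(\phi+k)} .
\end{align*}
Let $0<|k|\le1/2$. The domain of integration then has length $|k|$, and on it $|k|/C\le1-|\varrho|\le|1-\varrho|\le C|k|$. Summing over $d\in\Z$, the spectral density of the bead process satisfies, for $|q|\le\pi$,
\begin{align*}
S(k,q)=\frac1{2\pi}\int_{|\phi|\le1<|\phi+k|}\frac{1-|\varrho|^2}{|1-\varrho e^{-iq}|^2}\,d\phi\le\frac{Ck^2}{k^2+q^2}.
\end{align*}

The field $\chi(r,n)=h(r,n+1)-h(r,n)$ is stationary and takes the values $0$ and $-1$, so its spectral measure has mass at most one. By ergodicity this measure does not charge the line $k=0$. The derivative $\partial_r\chi$ is the difference of the point measures on two consecutive threads. Hence on $0<|k|\le1/2$ the spectral measure of $\chi$ has a density proportional to $|1-e^{iq}|^2S(k,q)/k^2$, which is bounded.

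Choose $v_0$ so that $\bar\varphi$ is supported in $(-v_0,v_0)$. Put
\begin{align*}
b_n=\e\sum_{m\le n}\bar\varphi(\e m),\qquad p_\e(r)=(\e/R)\,p(\e r/R).
\end{align*}
The $b_n$ are bounded. Since $\bar\varphi$ is smooth with integral zero, $|b_{n_*}|\le C\e^3$ by Poisson summation. Summation by parts shows that $h_0^\e(\varphi_R)$ is the centred version of
\begin{align*}
-\sum_{-n_*\le n<n_*}b_n\int p_\e(r)\chi(r,n)\,dr+b_{n_*}\int p_\e(r)h_0(r,n_*)\,dr .
\end{align*}
The last integral has $L^2$ norm at most $CR/\e$, so the second term is negligible. The variance of the first term is at most
\begin{align*}
C\sum_{|n|\le n_*}b_n^2\int p_\e^2+\Big(\sum_{|n|\le n_*}|b_n|\Big)^2\sup_{|k|>1/2}|\hat p_\e(k)|^2\le\frac CR+C\e^2,
\end{align*}
because $\hat p$ decays faster than any power.
\end{proof}

\end{document}
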